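\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Ms}{\overline{\mathcal M}}
\newcommand{\Mc}{\overline M}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\begin{flushleft}
\Large{\bf Teichm\"uller modular forms and Lang's conjectures for the moduli space of curves}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\bf Abstract:} \
We prove the conjectures of Green--Griffiths and Lang for the coarse moduli space of stable curves of large genus. The zero locus of a single integral Teichm\"uller modular form contains every entire curve and every subvariety which is not of general type. Away from this locus, the height of a curve over a function field has a bound independent of its bad reduction. We also prove the Bombieri--Lang conjecture for the moduli space over function fields of curves. No level structure is used.
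\vspace{3ex}

\noindent
{\bf 1. Introduction}
\vspace{2ex}

\noindent
Let $\Ms_g$ $(g\geq 3)$ be the moduli stack of complex stable curves, with coarse space $\Mc_g$, Hodge line bundle $\lambda$ and boundary divisor $\delta$. Sections of $\lambda^k$ are the {\it Teichm\"uller modular forms} of weight $k$ (cf. \cite{I1}). Mumford's isomorphism \cite{Mu}, whose integral normalization is written as an infinite product by Ichikawa \cite{I2}, identifies the canonical bundle of $\Ms_g$ with $\lambda^{13}(-2\delta)$. It therefore turns modular forms which vanish enough on the boundary into pluricanonical forms. This is the basis of the theorem of Harris--Mumford \cite{HM} and Eisenbud--Harris \cite{EH} that $\Mc_g$ is of general type for $g\geq 24$.

The conjectures of Green--Griffiths \cite{GG} and Lang \cite{L} predict much more: one proper closed subset of $\Mc_g$ should contain all entire curves and all subvarieties not of general type. The logarithmic analogue for smooth families is known by Viehweg--Zuo \cite{VZ} and Campana--P\u aun \cite{CP}. For compactified moduli spaces with a high level structure, there are hyperbolicity theorems of Nadel \cite{N}, Rousseau \cite{R} and Brunebarbe \cite{B}. The space $\Mc_g$ itself contains many rational curves, and to our knowledge the conjectures were open for it in every genus in which it is of general type. Recently Farkas \cite{Far} proved that the least genus of a curve through a general point of $\Mc_g$ grows at least linearly in $g$. Bakker--Grushevsky \cite{BG} proved that the slope of $\Mc_g$ has order $(\log g)^{-2}$, and their upper bound is an essential input here.

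In this paper we prove these conjectures for all sufficiently large $g$ (Theorem 3.4). We construct an integral Teichm\"uller modular form whose zero locus $Z\subset\Mc_g$ has the following properties.
\begin{itemize}
\item Every positive dimensional subvariety not contained in $Z$ is of general type.
\item The space $\Mc_g$ is Kobayashi hyperbolic modulo $Z$.
\item A non-isotrivial family over a base curve of genus $h$, not contained in $Z$, has $\deg\lambda\leq(1+o(1))\,g(h-1)$, whatever its singular fibres are.
\end{itemize}
Moreover, the non-isotrivial curves over any fixed function field $\C(B)$ of one variable are not Zariski dense in moduli. We do not compute the bound on $g$, and we prove nothing over number fields.

We follow Nadel's idea of cancelling the poles of the period map by a modular form, but two obstacles must be overcome. First, the usual argument with the Siegel metric needs slope $O(1/g)$, which is impossible by \cite{BG}. We use all the minors of the differential of the period map instead. Their poles are controlled by the rank of the local monodromy, as in the Arakelov inequalities of Faltings \cite{Fal} and Jost--Zuo \cite{JZ}. Second, a subvariety of the coarse space can pass through curves with automorphisms, where the minors have poles of order up to a multiple of $g$. The key point is to construct a form which vanishes to a correspondingly high order along all these loci at once. We do this by counting Taylor coefficients, a method going back to Tai \cite{T} and used for the boundary in \cite{BG}. The count reduces to estimates of Weil--Petersson volumes.
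\vspace{3ex}

\noindent
{\bf 2. Modular form with high vanishing}
\vspace{2ex}

\noindent
{\it 2.1. Degeneration and volume.}
Let $X$ be a smooth curve of genus $g$ over $\C((t))$. It has a stable model over $\C[[z]]$, where $z^N=t$, and the substitution $z\mapsto e^{2\pi i/N}z$ induces an automorphism $\sigma$ of the closed fibre $X_0$. Call a component of $X_0$ {\it fixed} if $\sigma$ is the identity on it. Let $\nu(X)$ be the number of nodes with both branches on fixed components, and put
$$
s(X)=\sum_{\text{non-fixed components}}(2g_i-2+n_i),\qquad c(X)=\nu(X)+s(X).
$$
Here $g_i$ is the geometric genus of the component and $n_i$ is the number of branches of nodes on it. Thus $c(X)=0$ exactly when $X$ has good reduction. For a modular form $F$ of weight $k$, let $\ord_X F\in\mathbb Q\cup\{\infty\}$ be its order in $t$ with respect to a generator of $\lambda^k$ for the stable model.

Let $\kappa$ be the Deligne self-pairing of the logarithmic dualizing sheaf on $\Ms_{h,n}$, and let $\psi_i$ be the cotangent classes. Then $\kappa$ is ample \cite{Co}, the $\psi_i$ are nef, and $\kappa\cong\lambda^{12}(-\delta)$ on $\Ms_g$ \cite{Mu}. We quote two results.
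\vspace{1ex}

(A) By \cite[Theorem 1.1]{BG}, for every $K>0$ and all large $g$, there are integers $k>0$ and $m\geq Kk$ such that $\lambda^k(-m\delta)$ has a nonzero section on $\Ms_g$.

(B) Let $V_{h,n}=\int_{\Ms_{h,n}}e^{2\pi^2\kappa}$. By \cite[Lemma 3.2]{Mi}, we have $V_{h-1,n+4}\leq V_{h,n+2}$ and
$$
\int_{\Ms_{h,n}} e^{\kappa+\sum x_i\psi_i}\leq e^{\pi\sum\sqrt{x_i}}\int_{\Ms_{h,n}} e^\kappa\qquad(x_i\geq0).
$$
By \cite[Theorem 1.2]{MZ}, for fixed $n$ the number $V_{h,n}$ is asymptotic to a positive constant times $(2h-3+n)!\,(4\pi^2)^{2h-3+n}h^{-1/2}$.
\vspace{1ex}

Below, $C$ denotes large constants independent of the genus, which may change at each occurrence. Put $\chi=2g-2$ and
$$
u(s)=(s-1)!\,A^s s^{-1/2},\qquad A=4\pi^2(2\pi^2)^{-3/2}.
$$
The first inequality in (B) reduces upper bounds for $V_{h,n}$ to the cases $n\leq3$. In the second, take $x_i=d_i^2$ and retain one term. We obtain, for all stable $(h,n)$,
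\begin{equation}
\int_{\Ms_{h,n}}e^\kappa\prod_i\psi_i^{d_i}\leq C^{n+1}u(2h-2+n)\prod_i\frac{C^{d_i}}{d_i!},
\qquad
\int_{\Ms_g}e^\kappa\geq\frac{u(\chi)}{C}.
\end{equation}

\noindent
{\it 2.2. Vanishing along a sector.}
A {\it sector} is a connected component $\mathcal Z$ of the stack of pairs $(X_0,\sigma)$, where $X_0$ is a stable curve of genus $g$ and $\sigma\neq1$ is an automorphism. On the deformation space of $X_0$, choose coordinates $x_i$ with
$$
\sigma^*x_i=e^{2\pi i w_i}x_i,\qquad 0\leq w_i<1.
$$
Locally $\mathcal Z$ is defined by the vanishing of the $x_i$ with $w_i>0$, and its conormal bundle is a sum of eigenbundles $\mathcal N=\bigoplus_{w>0}\mathcal N_w$.

Give $x_i$ the weight $w_i$. A section of a line bundle on $\Ms_g$ has {\it order at least $\mu$ along $\mathcal Z$} if, at every point of $\mathcal Z$, all monomials of its Taylor series have weight at least $\mu$. This does not depend on the coordinates, because every monomial of an eigenfunction with eigenvalue $e^{2\pi iw}$, $0\leq w<1$, has weight at least $w$.
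\vspace{2ex}

\noindent
{\bf Lemma 2.1.}
\begin{it}
Let $H$ be a smooth projective scheme, and let $p:H\to\mathcal Z$ be generically finite and surjective on each component. Suppose that each $p^*\mathcal N_w$ is filtered by subbundles with line bundle quotients. Suppose that the $i$-th of all these quotients has weight $w_i$ and injects into a nef line bundle $L_i$ of class $\xi_i$. Put
$$
J(\mathcal Z)=\frac1{\deg p}\int_H\frac{e^\kappa}{\prod_i(w_i-\xi_i)}.
$$
For an integer $\mu>0$ and sufficiently divisible $k\to\infty$, the sections of order at least $\mu k$ along $\mathcal Z$ have codimension at most $\left(e^\mu J(\mathcal Z)+o(1)\right)k^{3g-3}$ in $H^0(\Ms_g,\kappa^k)$.
\end{it}
\vspace{2ex}

\noindent
{\it Proof.}
Filter Taylor series first by weight and then by degree in the normal variables. The successive quotients are the bundles $\bigotimes_w\Sym^{\alpha_w}\mathcal N_w$ on $\mathcal Z$. Hence the codimension is at most
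\begin{equation}
\sum_{\sum w\alpha_w\leq\mu k}h^0\Bigl(\mathcal Z,\ \kappa^k\otimes\bigotimes_w\Sym^{\alpha_w}\mathcal N_w\Bigr).
\end{equation}
Let $N$ be the order of $\sigma$. Grade $\Sym(\mathcal N\oplus\mathcal O)$ by giving $\mathcal N_w$ degree $Nw$ and $\mathcal O$ degree $1$, and let $\mathcal P$ be the associated weighted projective bundle. Then (2) equals $h^0(\mathcal P,(\kappa\otimes\mathcal O(N\mu))^k)$.

The stack $\mathcal P$ has dimension $3g-3$ and contains the total space of the normal bundle as a dense open substack. Its generic stabilizer is trivial, since ${\rm Aut}(X_0)$ acts faithfully on the deformation space. The volume of a line bundle on $\mathcal P$ is therefore its volume on $\mathcal P\times_{\mathcal Z}H$ divided by $\deg p$.

On $H$, the filtrations bound the sum corresponding to (2) by
$$
\sum_{\sum w_i\alpha_i\leq\mu k}h^0\Bigl(H,\ \kappa^k\otimes\bigotimes_i L_i^{\alpha_i}\Bigr).
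$$
All these line bundles are nef. After twisting by one fixed very ample bundle, Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz} lets us compute each term by Riemann--Roch. The sum is thus at most $k^{3g-3}$ times
$$
o(1)+\int_{y_i\geq0,\ \sum w_iy_i\leq\mu}\Bigl(\int_He^{\kappa+\sum y_i\xi_i}\Bigr)dy .
$$
Insert the factor $e^{\mu-\sum w_iy_i}\geq1$ and integrate over all $y_i\geq0$. This gives the assertion.
\ $\square$
\vspace{2ex}

\noindent
{\it 2.3. Sum over sectors.}
Define $s(\mathcal Z)$ from $(X_0,\sigma)$ as in 2.1. We will see that it is constant on a sector.
\vspace{2ex}

\noindent
{\bf Proposition 2.2.}
\begin{it}
The data of Lemma 2.1 can be chosen so that, for every fixed $\beta>0$,
$$
\sum_{\mathcal Z}e^{\beta s(\mathcal Z)}J(\mathcal Z)=o(u(\chi))\qquad(g\to\infty).
$$
\end{it}

\noindent
{\it Proof.}
In this proof $C$ may depend on $\beta$.
\vspace{1ex}

{\it Step 1: description of the sectors.}
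For a node $q$ of $X_0$, let $L_q$ be the tensor product of the cotangent lines of its branches, and let $m$ be the length of its $\sigma$-orbit. Call $q$ {\it rigid} if $\sigma^m$ acts nontrivially on $L_q$. The $L_q$ are the conormal lines of the boundary branches. Hence the rigid nodes persist on the whole sector, while the other nodes are smoothed at its general point.

Cutting at the rigid nodes gives connected stable pointed curves, which we call {\it pieces}. A {\it vertex} is a $\sigma$-orbit of pieces. Suppose that a vertex $v$ has $M$ pieces, each of genus $g'$ with $n'$ marked points, and that $\sigma^M$ has order $N$ on them. Put
$$
Q_v=MN,\qquad s_v=M(2g'-2+n'),
$$
so that $\sum_vs_v=\chi$. Call $v$ {\it fixed} if $Q_v=1$, and {\it moving} otherwise. A node joining a fixed component to a non-fixed one is rigid. Hence $s(\mathcal Z)$ is the sum of the $s_v$ over the moving vertices.

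At a general point of the sector, a piece of $v$ is a $\mathbb Z/N$-cover of a smooth curve of some genus $h$. On this curve, mark the $l_v$ images of the marked points, called {\it legs}, and the $b$ other branch points. Put $n=l_v+b$. The Riemann--Hurwitz formula gives
$$
s_v/Q_v=2h-2+l_v+\sum_{i=1}^b(1-1/m_i)
$$
with integers $m_i\geq2$. A positive number of this form is at least $1/42$. Therefore
\begin{equation}
Q_v(h+n+1)\leq Cs_v,\qquad Q_v^{\,h+n}\leq C^{s_v},\qquad 2h-2+l_v\leq s_v/Q_v.
\end{equation}
Let $\mathcal H_v$ be the stack of admissible $\mathbb Z/N$-covers of curves in $\Ms_{h,n}$ \cite{ACV}. It is proper, of degree at most $N^{2h+n}$ over $\Ms_{h,n}$. The sum of the classes $\kappa$ of the pieces of $v$ differs from the pull-back of $Q_v\kappa$ by a nef class, the latter being the larger. This is because forgetting a marked point lowers $\kappa$ by a nef class.

An {\it edge} is an orbit of rigid nodes. It pairs two legs, or a leg with itself. Now order the $j$ vertices, select a piece of each, and order its legs and its other branch points. Generically this is a covering of the sector of degree $j!\prod_v(M\,l_v!\,b!)$. A point of this covering is specified by points of the $\mathcal H_v$, an involution of the set of all legs, and one of at most $m$ gluings for each edge of length $m$. By stabilization, these data map to $\mathcal Z$ over the boundary as well. We take $H$ generically finite over the stack of these data, with all pieces and special points labelled, and blow it up as needed. Integrals divided by the degree are unaffected by this last choice.
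\vspace{1ex}

{\it Step 2: the conormal bundle.}
The cotangent bundle of $\Ms_g$, pulled back to $H$, has the subbundle $\bigoplus L_q$, taken over the rigid nodes. The quotient is the sum of the cotangent bundles of the moduli stacks of the pieces. We bound the factors $(w_i-\xi_i)^{-1}$ coefficientwise. This is legitimate because all monomials in nef classes have nonnegative integrals.

Consider an edge of length $m\leq\min(Q_v,Q_{v'})$ joining $v$ and $v'$. It contributes $m$ line bundles isomorphic to $L_q$. Their weights are $w_0+i/m$ for $0\leq i<m$, where $w_0\geq1/(Q_vQ_{v'})$. The product of the inverse weights is at most $Q_vQ_{v'}e^m$. The class of $L_q$ is at most $\psi+\psi'$, where $\psi,\psi'$ are the classes at the two legs of the quotient curves. Including the number of gluings, the factor of this edge is dominated by
\begin{equation}
C^{Q_v+Q_{v'}}\,(1-4Q_vQ_{v'}\psi)^{-1}(1-4Q_vQ_{v'}\psi')^{-1}.
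\end{equation}

A fixed vertex contributes nothing to $\mathcal N$. Let $v$ be a moving vertex with $n>0$. Its $\zeta$-eigenbundle is isomorphic to the $\zeta^M$-eigenbundle of $\sigma^M$ for one piece. This injects into the bundle of quadratic differentials with at most simple poles at the marked points. Its rank is at most $4h+2n$, because its general fibre consists of sections of a line bundle of degree at most $4h-4+2n$ on the quotient curve.

Filter it by the order of vanishing at a point above the first marked point. These orders are at most $2s_v$. So each quotient injects into a power of the cotangent line at that point, with exponent between $1$ and $4s_v$. The weights are multiples of $1/Q_v$, and by (3) the product of their inverses is at most
$$
\bigl(Q_v^{Q_v}/Q_v!\bigr)^{4h+2n}\leq C^{s_v}.
$$
The total rank is at most $2s_v$. Thus the factor of $v$ is dominated by
\begin{equation}
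C^{s_v}\sum_{d\geq0}(8s_vQ_v\psi_1)^d.
\end{equation}

If $n=0$, we supply a marked point by taking $H$ over a general member of a large multiple of $\kappa$ on $\Ms_{h,1}$. After division by the degree, this amounts to integrating over $\Ms_{h,1}$ with an extra factor at most $\kappa$. So this case is bounded like the case $n=1$, with $e^{2Q_v\kappa}$ in place of $e^{Q_v\kappa}$.
\vspace{1ex}

{\it Step 3: the weight of a vertex.}
We apply (1) at each vertex, using $1/(d+d')!\leq1/(d!\,d'!)$ when two series meet at one marked point. Only terms of total degree $3h-3+n$ contribute. Hence the powers of $Q_v$ which accompany the classes in $e^{Q_v\kappa}$, (4) and (5) multiply to at most $C^{s_v}$, by (3). For a fixed vertex they equal $1$.

After these powers are removed, the series (5) gives $\sum_d(Cs_v)^d/d!\leq C^{s_v}$. A leg at $v$ paired with a leg at $v'$ gives $\sum_d(CQ_{v'})^d/d!\leq C^{Q_{v'}}$, and we charge this factor to the leg at $v'$. In total each leg of $v$ is charged $C^{Q_v}$.

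It follows that a fixed vertex with $s_v=s$ and $l_v=l$ has weight at most $C^{l+1}u(s)$. For a moving vertex, include the factors $e^{\beta s}$ and $1/b!$, the degree of $\mathcal H_v$, and the sum over the at most $C^s$ choices of $M,N,h,b$. By (3) and $Q_v\geq2$, its weight is at most
$$
C^s\max\frac{(2h+n)!}{b!}\leq C^s\max\,(2h+l)!\leq C^s\lfloor s/2\rfloor!.
$$
This is $o(u(s))$, and in particular at most $Cu(s)$.
\vspace{1ex}

{\it Step 4: summation.}
Let $I(l)\leq2^l\sqrt{l!}$ be the number of involutions of $l$ letters. If a sector has only one vertex, that vertex is moving. Such sectors contribute at most
$$
C^\chi\lfloor\chi/2\rfloor!\sum_lI(l)/l!=o(u(\chi)).
$$
The others contribute at most
$$
S=\sum_{j\geq2}\frac1{j!}\sum_{s_1+\cdots+s_j=\chi}\ \sum_{l_v\leq s_v+2}I(l_1+\cdots+l_j)\prod_{v=1}^j\frac{C^{l_v+1}u(s_v)}{l_v!}.
$$
Single out a vertex of largest size $s_0=\chi-T$, with $l_0$ legs. The remaining vertices have sizes at most $\chi/2$, and have $l'\leq3T$ legs altogether. We have
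$$
I(l_0+l')\leq C^{l_0+l'}\sqrt{l_0!}\;T^{l'/2},
$$
so the sum over $l_0$ is bounded by a constant. We also have $\chi\leq js_0$ and
$$
\frac{(s_0-1)!}{(\chi-1)!}\leq\Bigl(\frac e{\chi-1}\Bigr)^T,\qquad (s-1)!\leq e\Bigl(\frac se\Bigr)^s.
$$
Insert $1=(2/3)^T\prod(3/2)^{s_v}$, the product being over the remaining vertices. For large $\chi$ and $y=C\sqrt T$, we obtain
$$
S\leq Cu(\chi)\sum_{T=1}^{\chi-1}(2/3)^T\bigl(e^{\epsilon(y)}-1\bigr),
\qquad
\epsilon(y)=C\sum_{1\leq s\leq\chi/2}\Bigl(\frac{1.6\,s}{\chi}\Bigr)^s\sum_{l\leq s+2}\frac{y^l}{l!}.
$$
The innermost sum is at most $e^s\max(1,y/s)^{s+2}$. So a term with $s\leq\chi/10$ is at most $y^2(4.4\max(s,y)/\chi)^s$, and these terms sum to $O(y^3/\chi)$. A term with $s>\chi/10$ is at most $0.8^se^y$. Since $y=O(\sqrt\chi)$, these terms sum to $O(1/\chi)$. Therefore
$$
\epsilon(y)\leq CT^{3/2}/\chi\leq CT/\sqrt\chi,
$$
and dominated convergence gives $S=o(u(\chi))$.
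\ $\square$
\vspace{2ex}

\noindent
{\bf Theorem 2.3.}
\begin{it}
Let $K>0$. For all sufficiently large $g$, there is a nonzero integral Teichm\"uller modular form $F$, of some weight $k>0$, such that
$$
\ord_XF\geq Kk\,c(X)
$$
for every smooth curve $X$ of genus $g$ over $\C((t))$.
\end{it}
\vspace{2ex}

\noindent
{\it Proof.}
We may assume that $K$ is an integer. By (A), there is a form $F_1\neq0$ of weight $k_1$ which vanishes to order at least $2Kk_1$ along $\delta$. A node with both branches on fixed components has a $\sigma$-invariant smoothing parameter. On the stable model of $X$, this parameter is therefore divisible by $t$. Hence $\ord_XF_1\geq2Kk_1\nu(X)$.

For sufficiently divisible $j$, we have $h^0(\Ms_g,\kappa^j)\sim j^{3g-3}\int e^\kappa$. By (1), Lemma 2.1 and Proposition 2.2 with $\beta=24K$, there is a nonzero section $F_2$ of some $\kappa^j$ which has order at least $24Kj\,s(\mathcal Z)$ along every sector $\mathcal Z$. Mumford's isomorphism $\kappa\cong\lambda^{12}(-\delta)$ makes it a modular form of weight $k_2=12j$.

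The stable model of $X$ defines an equivariant arc in the deformation space of $X_0$. On this arc, a coordinate of weight $w$ has order at least $w$ in $t$. Hence $\ord_XF_2\geq2Kk_2s(X)$.

The form $F=F_1^{k_2}F_2^{k_1}$ now satisfies the required inequality. The forms of this weight which satisfy it constitute a vector space stable under ${\rm Aut}(\C)$. This space is therefore defined over $\mathbb Q$, and contains a nonzero integral form.
\ $\square$
\vspace{3ex}

\noindent
{\bf 3. Hyperbolicity}
\vspace{2ex}

\noindent
{\it 3.1. Minors of the period map.}
Fix $0<a<1$. Take $F$ as in Theorem 2.3 with $K=7/a$, and let $Z\subset\Mc_g$ be its zero locus. Every singular stable curve, and every curve with a nontrivial automorphism, is the stable reduction of some $X$ with $c(X)>0$. So $Z$ contains all these curves.

Let $\E$ be the Hodge bundle with its Hodge metric. Multiplication of differentials gives a map $\Sym^2\E\to\Omega^1_{\Ms_g}(\log\delta)$, which is the codifferential of the period map. It assigns to a tangent vector $v$ a symmetric form $\theta_v\in\Sym^2\E^*$. Outside $Z$ the curves are not hyperelliptic, so $v\mapsto\theta_v$ is injective by Noether's theorem.

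We scale $\theta$ by a constant so that the curvature of $\E^*$ in a direction $w$ is $-A_w$, where $A_w=\theta_w\theta_w^*$. Let $\xi$ be a nonvanishing holomorphic section of a tensor bundle built from $\E^*$, on which $A_w$ acts as a derivation. Let $\ell$ be a local frame of $\lambda$. The standard curvature formulas read
\begin{equation}
\partial_w\bar\partial_w\log\|\xi\|^2\geq\frac{\langle A_w\xi,\xi\rangle}{\|\xi\|^2},
\qquad
\partial_w\bar\partial_w\log\|\ell\|^2=-\|\theta_w\|^2 .
\end{equation}
At any point we may write $\theta_v=\sum\tau_i\,e_i\otimes e_i$, with $\tau_i\geq0$ and an orthonormal basis $e_i$ of $\E^*$. The $r\times r$ minors then form the tensor
$$
\Lambda^r\theta_v=\sum_{|I|=r}\tau_I\,e_I\otimes e_I\in(\Lambda^r\E^*)^{\otimes2},
\qquad \tau_I=\prod_{i\in I}\tau_i .
$$

Near the boundary, the Gram matrix of a holomorphic frame of $\E$ is bounded below and grows at most logarithmically. In particular $\|F\|$ is bounded. We regard $\lambda$ as a $\mathbb Q$-line bundle on $\Mc_g$.
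\vspace{2ex}

\noindent
{\bf Lemma 3.1.}
\begin{it}
Let $Y$ be a connected complex manifold, and let $f:Y\to\Mc_g$ be holomorphic with $f(Y)\not\subset Z$. For $0\leq r\leq g$ and $b\geq0$, the function
$$
\|\Lambda^r\theta_v\|\,\|F\|^{a/k}\,\|\ell\|^b
$$
tends to $0$ when $v\in T_Y$ stays bounded and its base point tends to a general point of a divisor in $f^{-1}(Z)$.
\end{it}
\vspace{2ex}

\noindent
{\it Proof.}
Near such a point, take coordinates $(t,y)$ such that $f^{-1}(Z)=\{t=0\}$ and the topological type of the stable curve is constant on $t=0$. Locally $\Mc_g$ is the quotient of a deformation space by a finite group, which acts freely outside $Z$. After a substitution $t=z^N$, the map $f$ thus lifts to the deformation space, equivariantly for an automorphism $\sigma$. The arcs $y={\rm const}$ define curves $X$ over $\C((t))$ with a common value $c=c(X)$.

If $c=0$, then $\theta_v$ and $\ell$ have bounded norm and $F$ vanishes on $t=0$, so we are done. Suppose that $c>0$, and let $g'$ be the sum of the geometric genera of the fixed components. The first Betti number of the dual graph is at most the number of nodes, and $g_i+n_i\leq3(2g_i-2+n_i)$ for every component. Hence $g-g'\leq3c$.

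Choose a frame of $\E$ whose first $g'$ members restrict on $z=0$ to holomorphic differentials on the normalizations of the fixed components, extended by zero. By averaging, we may take these members to be $\sigma$-invariant.

Each matrix entry of $\theta$ is a $1$-form with at most a logarithmic pole along $z=0$. Its value on $v$ is therefore $O(|t|^{-1})$. Its residue is a linear combination of products of the residues of the two differentials at the nodes. So the entries in the upper left $g'\times g'$ block are holomorphic. Being invariant, they descend to holomorphic forms in $(t,y)$, and are bounded on $v$.

A term in the expansion of any minor contains at most $2(g-g')$ entries outside this block. Hence $\|\Lambda^r\theta_v\|=O(|t|^{-6c})$. On the other hand, Theorem 2.3 bounds $\|F\|^{a/k}\|\ell\|^b$ by $|t|^{7c}$ times a power of $|\log|t||$.
\ $\square$
\vspace{2ex}

\noindent
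{\it 3.2. Curvature estimates.}
The first estimate is a Schwarz lemma for the compactified coarse space.
\vspace{2ex}

\noindent
{\bf Proposition 3.2.}
\begin{it}
Let $f$ be a holomorphic map from the unit disc to $\Mc_g$ with $f(0)\notin Z$. Then
$$
\|F(f(0))\|^{2a/k}\,\|\theta_{f'(0)}\|^2\leq5^g\sup\|F\|^{2a/k}.
$$
\end{it}

\noindent
{\it Proof.}
By shrinking the disc and passing to a limit, we may assume that $f$ is holomorphic on the closed disc and that $f^{-1}(Z)$ avoids the unit circle. Put $\rho=(1-|t|^2)^{-2}$, so that $\partial_t\bar\partial_t\log\rho=2\rho$. Let $\tau_i$ be the singular values of $\theta=\theta_{\partial/\partial t}$, and put $x_i=\tau_i^2/\rho$. Outside $f^{-1}(Z)$, define
$$
\Phi=\log\sum_{r=0}^g\rho^{-r}\|\Lambda^r\theta\|^2+\frac ak\log\|F\|^2 .
$$
The sum equals $\prod_i(1+x_i)$. It is the squared norm of the holomorphic section $(\Lambda^r\theta)_r$ of $\bigoplus_r(\Lambda^r\E^*)^{\otimes2}$, where the metric of the $r$-th summand is multiplied by $\rho^{-r}$. The negative of the curvature acts on $e_I\otimes e_I$ by $\sum_{i\in I}(2\tau_i^2-2\rho)$. As in (6), we get
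$$
\partial_t\bar\partial_t\Phi\ \geq\ 2\rho\sum_i\frac{x_i(x_i-1)}{1+x_i}-a\rho\sum_ix_i\ \geq\ \rho\Bigl(\sum_ix_i-4g\Bigr).
$$
By Lemma 3.1, $\Phi$ tends to $-\infty$ at the points of $f^{-1}(Z)$. On the unit circle all $x_i$ vanish. At an interior maximum we have $\sum x_i\leq4g$, and so $\prod(1+x_i)\leq5^g$. In either case the maximum of $e^\Phi$ is at most $5^g\sup\|F\|^{2a/k}$. Evaluate at $t=0$.
\ $\square$
\vspace{2ex}

For subvarieties of higher dimension, we use an elementary fact about spaces of matrices (cf. \cite{Fl}).
\vspace{1ex}

$(*)$ \ {\it If $\theta$ has maximal rank in a vector space of symmetric forms, then every form $\theta'$ in that space vanishes on $\ker\theta\times\ker\theta$.}
\vspace{1ex}

\noindent
Indeed, suppose that $\omega\in\ker\theta$ and $\theta'(\omega,\omega)\neq0$. For small $\epsilon\neq0$, the form $\theta+\epsilon\theta'$ is then nondegenerate on the span of $\omega$ and a complement of $\ker\theta$, which is a contradiction.
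\vspace{2ex}

\noindent
{\bf Proposition 3.3.}
\begin{it}
Let $f:Y\to\Mc_g$ be a nonconstant map as in Lemma 3.1, and let $r$ be the maximal rank of $\theta_v$ for tangent vectors $v$ of $Y\setminus f^{-1}(Z)$. Put $\eta=2$ if $\dim Y=1$, and $\eta=1$ otherwise. For $0\leq b\leq\eta-a$, the function
$$
\Psi_b(v)=\log\|\Lambda^r\theta_v\|^2+\frac ak\log\|F\|^2+b\log\|\ell\|^2
$$
extends plurisubharmonically to the total space of $T_Y$ over the domain of the frame $\ell$. At a vector of rank $r$, its Levi form in a direction lying over $w\in T_Y$ is at least $(\eta-a-b)\|\theta_w\|^2$.
\end{it}
\vspace{2ex}

\noindent
{\it Proof.}
At a vector $v$ of rank $r$, the tensor $\Lambda^r\theta_v$ is a multiple of $e_I\otimes e_I$, where $I=\{1,\dots,r\}$. By $(*)$, the entries $(\theta_w)_{ij}$ with $i,j>r$ vanish. So by (6), the Levi form of the first term is at least
$$
2\sum_{i\leq r}\sum_j|(\theta_w)_{ij}|^2\geq\|\theta_w\|^2 .
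$$
If $\dim Y=1$, then $w$ is proportional to $v$, and the left side equals $2\|\theta_w\|^2$. The other two terms of $\Psi_b$ contribute $-(a+b)\|\theta_w\|^2$. This proves the bound, and hence plurisubharmonicity over $Y\setminus f^{-1}(Z)$.

By Lemma 3.1, $\Psi_b$ is locally bounded above over the general points of the divisors in $f^{-1}(Z)$, so it extends there. The remaining set has codimension at least two, and plurisubharmonic functions extend across such sets.
\ $\square$
\vspace{2ex}

\noindent
{\it 3.3. Lang's conjectures.}
We use the following theorem of Campana--P\u aun \cite{CP}: if a tensor power of the cotangent bundle of a smooth projective variety contains a big line bundle as a subsheaf, then the variety is of general type.
\vspace{2ex}

\noindent
{\bf Theorem 3.4.}
\begin{it}
Let $0<a<1$. For all sufficiently large $g$, there is a nonzero integral Teichm\"uller modular form whose zero locus $Z\subsetneq\Mc_g$ has the properties {\rm (i)--(iii)} below, and {\rm (iv)} holds.
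\begin{itemize}
\item[\rm(i)] Every irreducible subvariety of $\Mc_g$ of positive dimension which is not contained in $Z$ is of general type.
\item[\rm(ii)] The Kobayashi pseudodistance between two distinct points of $\Mc_g$ is positive unless both lie in $Z$. Every nonconstant holomorphic map $\C\to\Mc_g$ has its image in $Z$.
\item[\rm(iii)] If $B$ is a smooth projective curve of genus $h$, and $f:B\to\Mc_g$ is nonconstant with $f(B)\not\subset Z$, then
$$
0<\deg f^*\lambda\leq(1+a)\,g\,(h-1).
$$
\item[\rm(iv)] For every smooth projective curve $B$, one proper closed subset of $\Mc_g$ contains the images of all nonconstant maps $B\to\Mc_g$.
\end{itemize}
\end{it}

\noindent
{\it Proof.}
(i) Let $f:Y\to\Mc_g$ be a desingularization of the subvariety. Since $12\lambda=\kappa+\delta$ and $f(Y)$ is not in the boundary, $f^*\lambda$ is big. Let $P$ be the bundle of lines in $T_Y$.

The functions $\exp\Psi_{1-a}$ are homogeneous of degree $2r$ in $v$. They define a singular metric on the $\mathbb Q$-line bundle $\mathcal O_P(-r)+(1-a)f^*\lambda$. By Proposition 3.3, the dual class $\mathcal O_P(r)-(1-a)f^*\lambda$ is pseudoeffective. Hence $\mathcal O_P(1)-D$ is pseudoeffective for some ample $\mathbb Q$-divisor $D$ on $Y$.

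For large $m$, the class $\mathcal O_P(1)+mD$ is ample. Adding $m+1$ times the preceding class shows that $\mathcal O_P(m+2)-D$ is big. So some symmetric power of $\Omega^1_Y$ contains an ample line bundle, and $Y$ is of general type by \cite{CP}.

(ii) The expression $\|F\|^{a/k}\|\theta_v\|$ is a continuous positive definite Hermitian norm on the tangent bundle of $\Mc_g\setminus Z$. By Proposition 3.2, its pull-back to any holomorphic disc in $\Mc_g$ is bounded by a fixed multiple of the Poincar\'e metric. A chain of discs from a point outside $Z$ to another point must leave a small neighbourhood of the first point. Its length therefore has a positive lower bound. The second assertion follows because the Kobayashi pseudodistance of $\C$ vanishes.

(iii) The degree is positive, as in (i). Applying Proposition 3.3 with $b=2-a$, we get
$$
(2-a)\deg f^*\lambda\leq r(2h-2).
$$
Now use $r\leq g$ and $2/(2-a)\leq1+a$.

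(iv) For maps with image not in $Z$, part (iii) bounds $\deg f^*\kappa\leq12\deg f^*\lambda$. These maps are therefore parametrized by finitely many smooth irreducible varieties $T$. It suffices to show that no evaluation map $Y=B\times T\to\Mc_g$ is dominant.

Suppose that one is dominant. At a general point $(x,y)$ of $Y$, corresponding to a curve $X$, the image of the tangent space of $T$ contains a hyperplane $W$ in the tangent space of $\Mc_g$. This hyperplane is the annihilator of a quadratic differential $q$ on $X$.

We claim that $\theta_v$ is nondegenerate for some $v\in W$. Otherwise, take $v\in W$ of maximal rank and a nonzero $\omega\in\ker\theta_v$. By $(*)$ we have $\omega^2\in\C q$, which determines $\omega$ up to a scalar, independently of $v$. Then $\omega\in\ker\theta_v$ for all $v\in W$. This means that $\omega\cdot H^0(X,\Omega^1_X)\subset\C q$, which is impossible.

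Thus $r=g$, and there is a tangent vector $v$ of $T$ at $y$ such that $\Psi_0$ is finite at $(x,y;v)$. The function $\Psi_0$ is defined on all of $T_Y$, as it does not involve $\ell$. So $x'\mapsto\Psi_0(x',y;v)$ is a subharmonic function on the compact curve $B$, not identically $-\infty$, and it must be constant. But the map $B\times\{y\}\to\Mc_g$ is nonconstant, so Proposition 3.3 shows that this function is strictly subharmonic at a general point. This contradiction completes the proof.
\ $\square$
\vspace{2ex}

Harris--Mumford \cite{HM} deduced from their theorem that a general curve of large genus does not move in a linear system on a non-ruled surface. We obtain a form of this statement which is uniform in the surface and in the linear system.
\vspace{2ex}

\noindent
{\bf Corollary 3.5.}
\begin{it}
For large $g$, the hypersurface $Z$ contains every smooth curve $X$ of genus $g$ which lies on a non-ruled smooth projective surface with $\dim|X|\geq1$.
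\end{it}
\vspace{2ex}

\noindent
{\it Proof.}
Suppose that $X$ is not in $Z$. A pencil containing $X$ defines a map $\mathbb P^1\to\Mc_g$, which is constant by Theorem 3.4 (iii). Since $X$ has no nontrivial automorphism, the pencil is birationally trivial. Then $X\times\mathbb P^1$ dominates the surface, which is therefore ruled.
\ $\square$

\end{document}
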